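\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}

\title[H\"older continuity of the entropy of hard ball gases]
{H\"older continuity of the entropy of hard ball gases and
semi-dispersing billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Kolmogorov--Sinai entropy of a gas of any number of hard
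balls, in any dimension, is H\"older continuous in the radii and the masses.
In the radii, every exponent below $1/2$ is attained. This follows from a
theorem on families of semi-dispersing billiards, which allows corners and
infinite horizon, and assumes neither hyperbolicity nor ergodicity. Then we
show that $1/2$ is the critical exponent for cylindric billiards with varying
radii: there is such a family whose entropy is not H\"older continuous with
any larger exponent.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Literature review}

A gas of elastic hard balls is a billiard in a high-dimensional domain whose
walls are convex cylinders. Its Kolmogorov--Sinai entropy is the integrated
sum of its positive Lyapunov exponents. Sinai and Chernov expressed this
entropy by the curvature of unstable wave fronts \cite{Sinai,Ch91,Ch00}. The
curvature depends on the entire past of an orbit, and an arbitrarily small
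change of the radius changes the past collisions. So the formula does not tell
how regularly the entropy depends on the parameters.

For smooth uniformly hyperbolic systems, the entropy is differentiable in the
parameters, and the proofs rest on structural stability \cite{KW,Contreras}.
Billiards are not structurally stable. Continuity of the entropy for planar
hyperbolic billiards was studied by Chernov \cite{Ch91}, and its smoothness was
examined numerically by Garrido \cite{Garrido}; see \cite{Ch97,Ch00} for surveys
and open questions. For the planar Lorentz gas with disjoint scatterers, Demers
and Zhang proved that the spectral data of the transfer operator are H\"older
continuous in the table \cite{DZ}. Chernov and Dolgopyat proved, for finite
horizon, that the diffusion matrix is log-Lipschitz \cite{CD}. Al Dowais proved
differentiability of the Lyapunov exponent for planar open billiards \cite{AD}.

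These quantitative results use uniform hyperbolicity. A gas of three or more
balls is different. Each collision disperses only a few directions, there are
arbitrarily long orbit segments with neutral directions, and the flow is
discontinuous at multiple collisions. Ergodicity on the torus was proved by
Sim\'anyi \cite{Simanyi}, but the proof gives no rates; see \cite{Szasz} for the
difficulties of the multidimensional theory. We know of no earlier modulus of
continuity for the entropy of these gases.

In this paper we prove a H\"older bound, and we find the critical exponent for
changes of radii in cylindric billiards. We use several known tools. One is
Hill's formula, which relates the Jacobian of an orbit to the Hessian of its
length \cite{MM,BT}. Another is the comparison of finite-time exponents at times
$T$ and $2T$, used for Schr\"odinger cocycles by Goldstein and Schlag \cite{GS}.
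We also compute the change of a measure by differentiating a volume ratio along
a shadowing vector, as Ni and Tong do for uniformly hyperbolic attractors
\cite{NT}. In our setting only finite segments can be shadowed. The convexity
of the walls takes the place of hyperbolicity, and it gives bounds which are
polynomial in the length of the segment.

\subsection{Main results}

Let the parameter $p$ range over a compact convex subset $\cP$ of a Euclidean
space. Let $D\ge2$, let $\Gamma$ be a discrete subgroup of $\R^D$, possibly
trivial, and let $g_p$ be an inner product on $\R^D$ which is $C^3$ in $p$. The
walls are given by $C^3$ functions $f_j(p,q)$ which are convex in $q\in\R^D$.
Translations by $\Gamma$ permute the $f_j$, and each bounded set meets only
finitely many of the sets $\{q:\min_pf_j(p,q)\le1\}$. Primes on $f_j$ denote
derivatives in $q$. The billiard table is
\[
  Q_p:=\{q: f_j(p,q)\ge0 \text{ for all } j\}/\Gamma .
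\]
We call this a \emph{semi-dispersing family} if the following hold.
\begin{itemize}
\item[(A1)] Each $Q_p$ has positive volume, and all $Q_p$ lie in one compact
  subset of $\R^D/\Gamma$.
\item[(A2)] At each point of $Q_p$, the differentials $f_j'$ of those $f_j$
  which vanish there are nonzero and pairwise linearly independent.
\end{itemize}
There is no further condition on points where three or more walls meet. The
table may be disconnected, and its topology may change with $p$.

Let $h(p)$ be the entropy of the billiard flow in $(Q_p,g_p)$, at unit speed,
with respect to the normalized Liouville measure. Our exponent depends on two
indices:
\[
\begin{aligned}
  a&:=0 \text{ if $g_p$ and all $f_j'$ are independent of $p$},
  &a&:=1\text{ otherwise};\\
  b&:=0 \text{ if all $f_j$ are polynomials of degree $\le2$ in $q$},
  &b&:=1\text{ otherwise}.
\end{aligned}
\]
For example, a cylindric billiard is a flat torus minus finitely many tubular
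neighborhoods of subtori. Varying the radii of the tubes gives $a=b=0$.

\begin{theorem}[H\"older continuity]\label{t:main}
For every semi-dispersing family there is $C$ such that, whenever
$0<\eps:=|p-\tilde p|\le1/2$,
\[
  |h(p)-h(\tilde p)|\le C\,\eps^{1/(2+a+b)}\log^3(1/\eps).
\]
\end{theorem}

Now consider $N\ge2$ balls in dimension $\nu\ge2$, with radii $r_i>0$, masses
$m_i>0$, and kinetic energy $1/2$. They move in a bounded convex polytope or in
the torus $\R^\nu/\Z^\nu$. On the torus, we may also set the total momentum to
zero and factor out the translations. Call the radii \emph{admissible} if the
configuration space has positive volume and, in the case of the torus, no
$2(r_i+r_j)$ with $i\ne j$ is the length of a vector of $\Z^\nu$. The last
condition holds if all $r_i<1/4$.

\begin{corollary}[hard balls]\label{t:balls}
On the set of admissible parameters, the entropy of the hard ball gas is
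locally H\"older continuous in the radii with every exponent below $1/2$. It is
locally H\"older continuous in the radii and masses jointly with every exponent
below $1/3$.
\end{corollary}

This includes the radii at which some of the balls can jam, or components of
the configuration space merge. In particular, we do not use the uniform bound
on the number of collisions from \cite{BFK}, which needs nondegenerate corners.

\begin{theorem}[optimality]\label{t:sharp}
There is a semi-dispersing family with $a=b=0$, consisting of planar cylindric
billiards with varying radii, with the following property. There are $c>0$ and
pairs of distinct, arbitrarily close parameters $p,\tilde p$ such that
\[
  |h(p)-h(\tilde p)|\ge c\,|p-\tilde p|^{1/2}.
\]
\end{theorem}

So for $a=b=0$, theorem~\ref{t:main} is sharp up to the logarithm, and the
entropy of an algebraic family need not be Lipschitz. We do not claim that the
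exponents $1/3$ and $1/4$ are optimal. The example is not a gas of several
balls, and we do not decide whether the entropy of such a gas is
differentiable.

Section~\ref{s:scales} writes the entropy as a sum over dyadic time scales $T$,
where scale $T$ contributes $O(T^{-1}\log T)$. Section~\ref{s:perturb} estimates
the change of each term, and proves theorem~\ref{t:main} and
corollary~\ref{t:balls}. Section~\ref{s:sharp} proves theorem~\ref{t:sharp}.
Two measure estimates are proved in the appendices.

\section{Entropy as a sum over time scales}\label{s:scales}

\subsection{Notations}

Constants $C$ depend only on the family, and may change from line to line.
Norms, inner products and volumes refer to $g_p$. Let $\Phi^t$ be the flow,
$\mu$ the normalized Liouville measure, and $\E$ the expectation under $\mu$.
Let $V(p)$ be the volume of $Q_p$. We lift orbits to $\R^D$.

By compactness, at each point of the table at most $C$ of the $f_j$ are $\le1$,
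and their derivatives in $(p,q)$ up to order three are bounded there by $C$.
Hence a free flight from $q$ to the wall $\{f_j=0\}$ has length at least
$\min\{1,f_j(q)\}/C$.

An orbit segment of length $L$ is \emph{regular} if its endpoints lie on no
wall, it has finitely many collisions, each collision is transversal and lies
on exactly one wall, and $L/2$ is not a collision time. For each $L$, almost
every initial condition gives a regular segment. We denote its endpoints by
$q_0,q_{n+1}$, its collision points by $q_1,\dots,q_n$, and its collision times
by $t_k$. The flight from $q_k$ to $q_{k+1}$ has length $\tau_k$ and unit
velocity $v_k$. Let $P_k$ be the orthogonal projection to $v_k^\perp$, and let
$\xi_k:=\ip{v_k,\cdot}$.

Abusing notation, we write $f_k$ for the function of the wall at $q_k$, with
derivatives evaluated at $q_k$. Let $n_k$ be the inward unit normal, and
$c_k:=\ip{v_k,n_k}>0$. Set $c_0=c_{n+1}:=1$. The law of reflection is
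\begin{equation}\label{e:reflect}
  \xi_k-\xi_{k-1}=\lambda_kf_k',
  \quad\text{where}\quad \lambda_k:=2c_k/|f_k'| .
\end{equation}
Note that $c_k/C\le\lambda_k\le Cc_k$. By convexity, consecutive collisions are
on different walls of the lifted table.

We identify the spaces $v_k^\perp$ by the reflections. A transversal Jacobi
field $z(t)$ is then continuous and piecewise linear. At time $t_k$ its
derivative jumps by $\Theta_kz$, where
\[
  \ip{\Theta_kP_kx,P_kx}=\lambda_kf_k''(x,x)\ge0
  \quad\text{for }x\perp n_k .
\]
For $x\perp n_k$ we have $|P_{k-1}x|=|P_kx|\ge c_k|x|$. Hence
$\|\Theta_k\|\le C/c_k$.

Let $Y(t)$ be the matrix Jacobi field with $Y(0)=0$ and $Y'(0)=\mathrm{Id}$.
Then $U(t):=Y'Y^{-1}$ is the curvature operator of the front emitted from
$q_0$. It is symmetric, it satisfies $(U^{-1})'=\mathrm{Id}$ during flights,
and it increases by $\Theta_k$ at collisions. Hence
\begin{equation}\label{e:U}
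  1/t\le U(t)\le 1/(t-t_k) \quad\text{for } t_k<t<t_{k+1},
\end{equation}
where $t_0:=0$ and $t_{n+1}:=L$. The \emph{normalized Jacobian} of the segment
is
\[
  J=J_L:=L^{1-D}\det Y(L).
\]

Let $B_t$ be the curvature operator, at a given phase point, of the front
emitted from the position occupied $t$ time units earlier. As $t\to\infty$, it
decreases to an operator $B$, which is Sinai's continued fraction. The only
result on entropy that we quote is the Sinai--Chernov formula for
semi-dispersing billiard flows,
\begin{equation}\label{e:SC}
  h=\E\tr B .
\end{equation}
See \cite{Sinai,Ch91,Ch97,Ch00}. It is a form of Pesin's identity for maps with
singularities \cite{KS}, and it does not require ergodicity.

\subsection{Expressing the Jacobian by the Hessian of the length}

For a sequence of vectors $x=(x_0,\dots,x_{n+1})$ in $\R^D$, write
$\Delta x_k:=x_{k+1}-x_k$, and define
\begin{equation}\label{e:H}
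  H(x):=\sum_{k=0}^n\frac{|P_k\Delta x_k|^2}{\tau_k}
  +\sum_{k=1}^n\lambda_kf_k''(x_k,x_k).
\end{equation}
Every term is nonnegative. We write $H(\cdot,\cdot)$ for the associated
bilinear form. Call $x$ \emph{tangent} if $x_0=x_{n+1}=0$ and $x_k\perp n_k$
for $1\le k\le n$. On tangent sequences, $H$ is the Hessian of the length with
fixed endpoints. Since $|P_kx_{k+1}|=|P_{k+1}x_{k+1}|$, the triangle and
Cauchy--Schwarz inequalities give, for tangent $x$,
\begin{equation}\label{e:poincare}
  c_k|x_k|\le|P_kx_k|\le\sum_{i<k}|P_i\Delta x_i|\le\sqrt{L\,H(x)} .
\end{equation}
So $H$ is positive definite on tangent sequences. Let $\det H$ be its
determinant there, in orthonormal bases of the spaces $n_k^\perp$.

\begin{lemma}[Hill's formula]\label{l:hill}
For a regular segment,
\[
  J=L^{1-D}\det H\,\prod_{k=0}^n\tau_k^{D-1}\prod_{k=1}^nc_k^{-2},
  \qquad\text{and}\qquad
  0\le\log J\le CL\sum_{k=1}^n\frac1{c_k}.
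\]
\end{lemma}

\begin{proof}
The map $x_k\mapsto z_k:=P_kx_k$ has Jacobian $c_k$. In the variables $z_k$, the
form $H$ has a block tridiagonal matrix $H_0+\Theta$. Its diagonal blocks are
$\tau_{k-1}^{-1}+\tau_k^{-1}+\Theta_k$, and its off-diagonal blocks are
$-\tau_k^{-1}$. By the Jacobi equation, the pivots in block Gaussian
elimination are $\tau_k^{-1}Y(t_{k+1})Y(t_k)^{-1}$. Multiply their determinants
and use $Y(t_1)=\tau_0\mathrm{Id}$ to get the formula.

The same computation with $\Theta=0$ shows that $J=\det(H_0+\Theta)/\det H_0$.
Hence $0\le\log J\le\tr(H_0^{-1}\Theta)$. By the argument for
\eqref{e:poincare}, the diagonal blocks of $H_0^{-1}$ have norm at most $L$.
\end{proof}

\subsection{One determinant for each time scale}

We use Santal\'o's formula. For a nonnegative function $u$,
\begin{equation}\label{e:santalo}
  \E\sum_{k=1}^nu(t_k,q_k,v_k)
  =\frac1{V|S^{D-1}|}\int_0^L\!\int_{\partial Q_p}\!\int_{\ip{v,n(q)}>0}
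  u(t,q,v)\ip{v,n(q)}\,dv\,dq\,dt .
\end{equation}
In particular, $\E\sum1/c_k\le CL$, so $\E\log J_L$ is finite. Define
\[
  I_L:=\log J_L-\log J_{L/2}-\log J_{L/2}\circ\Phi^{L/2},
  \qquad
  \tau_*:=\min_{0\le k\le n+1}|t_k-L/2| .
\]

\begin{lemma}\label{l:I}
We have $0\le I_L\le(D-1)\log(L/(2\tau_*))$. Moreover, $\mu(\tau_*\le t)\le Ct$
for $t<L/2$, and $\E I_L\le C\log(2+L)$.
\end{lemma}

\begin{proof}
Let $\hat Y$ be the matrix Jacobi field with $\hat Y(L)=0$ and
$\hat Y'(L)=-\mathrm{Id}$, and let $S:=-\hat Y'\hat Y^{-1}$. The Wronskian
$\hat Y^TY'-\hat Y'^TY$ is constant. Comparing its values at $L$ and $L/2$, we
get $Y(L)=\hat Y^T(U+S)Y|_{L/2}$. The same identity for the second half shows
that $\det\hat Y(L/2)=(L/2)^{D-1}J_{L/2}\circ\Phi^{L/2}$. Hence
\[
  I_L=\log\det\Big(\frac L4(U+S)\Big)\Big|_{L/2}.
\]
By \eqref{e:U} and its time reversal, both $U$ and $S$ lie between $2/L$ and
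$1/\tau_*$ at time $L/2$. This proves the first claim. By \eqref{e:santalo},
the expected number of collisions in an interval of length $2t$ is at most
$Ct$. This proves the second claim, and the third follows by integration.
\end{proof}

It is convenient to average over the length. Fix a smooth $\psi\ge0$ supported
in $(1,2)$, with $\int u\psi(u)\,du=1$. For a function $F=F_L$ of segments, put
\[
  [F]_p(T):=\frac1T\int\psi(u)\,\E F_{uT}\,du .
\]

\begin{lemma}[sum over scales]\label{l:scales}
For every $T_0>0$,
\[
  h(p)=[\log J]_p(T_0)+\sum_{m\ge1}[I]_p(2^mT_0).
\]
For $\Lambda\ge2$, the terms with $2^mT_0>\Lambda$ add up to at most
$C\Lambda^{-1}\log\Lambda$.
\end{lemma}

\begin{proof}
We have $(\log\det Y)'=\tr U(t)=\tr B_t\circ\Phi^t$. Since $\mu$ is invariant,
\[
  \E\log J_L-\E\log J_1+(D-1)\log L=\int_1^L\E\tr B_t\,dt .
\]
The left side is finite, and $B_t$ decreases to $B$. By \eqref{e:SC},
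$L^{-1}\E\log J_L\to h$, and hence $[\log J]_p(T)\to h(p)$. Invariance also
gives $[I]_p(T)=[\log J]_p(T)-[\log J]_p(T/2)$, so the series telescopes. The
bound on its tail follows from lemma~\ref{l:I}.
\end{proof}

\section{Perturbing one time scale}\label{s:perturb}

We follow a segment as $p$ changes, keeping its endpoints and its sequence of
walls fixed. We first bound the displacement of the collision points. Then we
bound the derivative of $J$. This controls both the function $I_L$ and the
measure, since in endpoint coordinates the Liouville density is proportional to
$1/(L^{D-1}J)$. A cutoff removes the segments which are about to become
singular.

\subsection{Distance to singularities}

For a collision of a regular segment, define
\[
  e_k:=\min\{1,\ f_i(q_k): f_i\text{ is not the wall at }q_k\},
  \quad
  d_k:=\min\{e_k,\,t_k,\,|t_k-\tfrac L2|,\,L-t_k\}.
\]
Both flights next to $q_k$ have length at least $d_k/C$. This remains true if
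the segment is cut at its midpoint.

The next quantity measures near misses. For each closed flight, take the
minimum over the flight of all $f_i$, except those of the walls hit at its two
ends. Let $\varrho>0$ be the smallest of these minima and $1$. Define
\[
  Z:=\frac1\varrho+\sum_{k=1}^n\Big(\frac1{d_k}+\frac1{c_k}\Big),
  \qquad
  w_k:=\frac1{c_kd_k}+\frac1{c_k^2},
  \qquad
  W:=\frac1\varrho+\sum_{k=1}^nw_k .
\]
The following lemma is proved in appendix~\ref{a:rare}. This is where the
pairwise independence in (A2) is used.

\begin{lemma}\label{l:rare}
The volume $V(p)$ is Lipschitz. For $L>0$, $t>0$ and $K\ge2$,
\begin{gather}
  \E\sum_kc_k^{-1}\one_{e_k\le t}\le CLt,
  \qquad
  \E\sum_kc_k^{-1}\one_{c_k\le t}\le CLt, \label{e:rare1}\\
  \E\big(W\one_{Z\le2K}\big)\le C(1+L)\log K,
  \qquad
  \mu(Z>K)\le C(1+L)\frac{\log K}K . \label{e:rare2}
\end{gather}
\end{lemma}

For the rest of this section, fix $\Lambda\ge4$ and a scale
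$\Lambda^{-1/2}\le T\le\Lambda$. Set
\[
  K:=\Lambda\Big(1+\frac1T\Big),\qquad
  A:=\sqrt K\,(1+T)^a,\qquad
  M:=\sqrt T\,A,\qquad
  M_*:=M(1+T)^b .
\]
Note that $T\le K$ and $\max\{1,T\}\le\sqrt{TK}\le M$. Let $p=p(s)$ move along
a line segment in $\cP$ with unit speed. A dot denotes $d/ds$.

\subsection{Shadowing with fixed endpoints}

Since $H$ is nondegenerate, the implicit function theorem applies to the
equations $f_k(p,q_k)=0$ and \eqref{e:reflect}. So near a regular segment, the
regular segments are parametrized by $(s,q_0,q_{n+1})$, and the collision
points are $C^2$ functions of these coordinates. Keep $q_0$ and $q_{n+1}$
fixed, and let $y_k:=\dot q_k$.

\begin{lemma}[shadowing vector]\label{l:shadow}
Consider a regular segment with $n\ge1$, $T\le L\le2T$ and $Z\le2K$. Then
\[
  H(y)\le CA^2,\qquad
  |P_ky_k|+|P_{k-1}y_k|\le CM,\qquad
  |y_k|+|\dot t_k|\le\frac{CM}{c_k},\qquad
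  |\dot L|\le CM .
\]
The velocity of the midpoint of the segment is also bounded by $CM$.
\end{lemma}

\begin{proof}
We have $\sum1/\tau_k\le CK$, and $n^2\le L\sum1/\tau_k$. Hence
\begin{equation}\label{e:n}
  n\le C\sqrt{TK}\le CM .
\end{equation}
Write $y=\eta+x$, where $x$ is tangent, $\eta_0=\eta_{n+1}=0$, and $\eta_k$ is
a multiple of $n_k$. Differentiating $f_k(p,q_k)=0$ gives $|\eta_k|\le C$. So
$H(\eta)\le CK$.

Differentiating $\xi_k=g_p(\Delta q_k,\cdot)/\tau_k$, we get
\begin{equation}\label{e:xi}
  \dot\xi_k=\frac{\ip{P_k\Delta y_k,\cdot}}{\tau_k}+\beta(v_k),
  \quad\text{where}\quad
  \beta(v):=\dot g(v,\cdot)-\tfrac12\dot g(v,v)\ip{v,\cdot}.
\end{equation}
Now differentiate \eqref{e:reflect}, apply the result to $x_k$, and sum over
$k$. The terms with $\dot\lambda_k$ vanish because $f_k'(x_k)=0$. After
summation by parts,
\[
  H(y,x)=\sum_{k=1}^n\big(\beta(v_k)-\beta(v_{k-1})
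  -\lambda_k\partial_sf_k'\big)(x_k).
\]
If $a=0$, the right side is zero. If $a=1$, the $k$-th covector has norm at
most $Cc_k$, since $|v_k-v_{k-1}|=2c_k$. By \eqref{e:poincare} and \eqref{e:n},
the right side is then at most $Cn\sqrt{LH(x)}\le CT\sqrt{KH(x)}$. In both
cases,
\[
  H(x)=H(y,x)-H(\eta,x)\le CA\sqrt{H(x)} .
\]
Hence $H(x)$ and $H(y)$ are at most $CA^2$. The bounds on $y_k$ and its
projections follow from \eqref{e:poincare}.

Consider the part of the segment from $q_0$ to a moving point $q_*$ on it. Let
$v_*$ be the velocity on arrival at $q_*$. We have
$\dot\tau_k=\xi_k(\Delta y_k)+O(\tau_k)$ and $f_k'(y_k)=-\partial_sf_k$. By
\eqref{e:reflect}, the length of this part has derivative
\[
  \ip{v_*,\dot q_*}+\sum\lambda_k\partial_sf_k+O(L)=\ip{v_*,\dot q_*}+O(M).
\]
Taking $q_*=q_k$ and $q_*=q_{n+1}$ bounds $\dot t_k$ and $\dot L$. If $q_*$ is
the midpoint, this derivative equals $\dot L/2$, so
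$|\ip{v_*,\dot q_*}|\le CM$. The transversal part of $\dot q_*$ is a convex
combination of $P_ky_k$ and $P_ky_{k+1}$, where $k$ is the flight containing
$q_*$. So it is also $O(M)$.
\end{proof}

\subsection{Derivative of the Jacobian}

\begin{lemma}\label{l:jac}
Under the assumptions of lemma~\ref{l:shadow},
\[
  \Big|\frac d{ds}\log J_L\Big|+|\dot I_L|+\frac{|\dot L|}L+\frac{|\dot Z|}Z
  \le CM_*W
\]
wherever the derivatives exist.
\end{lemma}

\begin{proof}
We first bound the derivative of $\log J$ for the whole segment and for each of
its halves. A half without collisions has $J\equiv1$. In the other cases,
relabel the vertices as $q_0,\dots,q_{n+1}$; one endpoint may now move. We use
only the bounds
\begin{equation}\label{e:hyp}
  H(y)\le CA^2,\qquad |y_k|\le CM/c_k\quad(0\le k\le n+1).
\end{equation}
They hold by lemma~\ref{l:shadow}, since cutting a flight only decreases its
term in $H(y)$. We keep the numbers $d_k,w_k$ of the whole segment. Put
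$\bar w_k:=w_k+w_{k+1}$, where $w_0=w_{n+1}:=0$. Each flight has a collision at
one end at least, and $\tau_k\le2T$. Hence
\begin{equation}\label{e:flight}
  \frac1{\tau_k}\Big(\frac1{c_k}+\frac1{c_{k+1}}\Big)\le C\bar w_k,
  \qquad
  \frac A{\sqrt{\tau_k}}\le\frac{CM}{\tau_k}.
\end{equation}

\emph{Step 1: the scalar factors in Hill's formula.}
From $|\dot\tau_k|\le|y_k|+|y_{k+1}|+C\tau_k$ we get
\[
  |\dot\tau_k|/\tau_k\le CM\bar w_k .
\]
This also bounds the logarithmic derivative of the total length by $CMW$. By
\eqref{e:xi}, \eqref{e:hyp} and \eqref{e:flight},
$|\dot\xi_k|\le CM/\tau_k+C$. Differentiating \eqref{e:reflect} gives
\[
  |\dot\lambda_k|\le C\big(|\dot\xi_k|+|\dot\xi_{k-1}|+\lambda_k(1+|y_k|)\big)
  \le CM/d_k .
\]
Since $c_k=\lambda_k|f_k'|/2$, it follows that
\begin{equation}\label{e:cdot}
  |\dot\lambda_k|/\lambda_k+|\dot c_k|/c_k\le CMw_k .
\end{equation}

\emph{Step 2: the determinant of $H$.}
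Fix a value of $s$. Identify $n_k^\perp$ with the tangent space of the wall at
nearby values of $s$, by projecting along the fixed vector $n_k$. A tangent
sequence $x$ then moves with velocity
\[
  \dot x_k=-\big(f_k''(y_k,x_k)+\partial_sf_k'(x_k)\big)\,n_k/|f_k'| .
\]
This velocity is normal to the wall. So the Gram determinant of a transported
orthonormal basis of $n_k^\perp$ has derivative $O(1)$, which comes only from
$\dot g$. Hence
\begin{equation}\label{e:trace}
  \frac d{ds}\log\det H=\tr(H^{-1}\dot H)+O(n).
\end{equation}

Let $x$ be tangent with $H(x)=1$. Since $f_k''$ is nonnegative, the
Cauchy--Schwarz inequality gives $\lambda_k|f_k''(y_k,x_k)|\le CA$. Also
$|x_k|\le\sqrt{2T}/c_k\le CA/c_k$. So
\begin{equation}\label{e:xdot}
  |\dot x_k|\le CA/c_k .
\end{equation}

We differentiate each term of \eqref{e:H}. With $u:=\Delta x_k$, the term of
the $k$-th flight is $(g(u,u)-\xi_k(u)^2)/\tau_k$. Write
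$u=P_ku+\xi_k(u)v_k$ and use \eqref{e:xi}. The terms containing
$\dot g(v_k,\cdot)$ cancel, and the derivative equals
\[
  \frac{\dot g(P_ku,P_ku)}{\tau_k}
  -\frac{\dot\tau_k}{\tau_k}\frac{|P_ku|^2}{\tau_k}
  -\frac{2\xi_k(u)\ip{P_k\Delta y_k,P_ku}}{\tau_k^2}
  +\frac{2\ip{P_ku,\Delta\dot x_k}}{\tau_k}.
\]
Here $|P_ku|\le\sqrt{\tau_k}$, $|P_k\Delta y_k|\le CA\sqrt{\tau_k}$, and
$|\xi_k(u)|\le\sqrt{2T}(c_k^{-1}+c_{k+1}^{-1})$. By \eqref{e:flight} and
\eqref{e:xdot}, each of the four terms is $O(M\bar w_k)$.

The term of the $k$-th collision has derivative
\[
  \dot\lambda_kf_k''(x_k,x_k)+2\lambda_kf_k''(x_k,\dot x_k)
  +\lambda_k\partial_sf_k''(x_k,x_k)+\lambda_kf_k'''(y_k,x_k,x_k).
\]
The first term is $O(Mw_k)$ by \eqref{e:cdot}. By Cauchy--Schwarz, the second
is $O(|\dot x_k|)$. This is $O(Mw_k)$, because
$d_k\le\min\{1,2T\}\le\sqrt{2T}$ gives $A\le CM/d_k$. The third is $O(T/c_k)$,
which is also $O(Mw_k)$. The fourth is zero if $b=0$, and it is $O(MT/c_k^2)$
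if $b=1$. So the sum is $O(M_*w_k)$.

We have written $\dot H$ as a sum of quadratic forms, each bounded in absolute
value by $CM_*\bar w_kH$ or $CM_*w_kH$. Each form depends on at most two of the
vectors $x_k$, so its rank is at most $2D$. Hence
$|\tr(H^{-1}\dot H)|\le CM_*W$. By \eqref{e:trace}, step 1 and
lemma~\ref{l:hill}, the derivative of $\log J$ is $O(M_*W)$ for the segment and
for both halves. This also bounds $\dot I_L$.

\emph{Step 3: the function $Z$.}
We return to the whole segment. By lemma~\ref{l:shadow},
$|\dot d_k|\le CM/c_k$, so $|\dot d_k|/d_k\le CMw_k$. The function $\varrho$ is
locally Lipschitz. Parametrize each flight affinely by $[0,1]$. If $\varrho<1$
and $\dot\varrho$ exists, then $\dot\varrho$ is the $s$-derivative of some
$f_i$ at a minimizing value of this affine parameter. There are three cases.
\begin{itemize}
\item At an endpoint of the segment, which is fixed, $|\dot\varrho|\le C$.
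\item Inside the $k$-th flight, $f_i'(v_k)=0$. Only the transversal
  displacement matters, so $|\dot\varrho|\le CM$.
\item At a collision point $q_k$, we have $\varrho\ge d_k$ and
  $|\dot\varrho|\le CM/c_k$.
\end{itemize}
In all cases $|\dot\varrho|/\varrho\le CMW$. Together with \eqref{e:cdot}, this
gives $|\dot Z|\le CMWZ$.
\end{proof}

\subsection{Change of the average}

\begin{proposition}\label{p:scale}
Let $F_L$ be $I_L$ or $\min\{1,\log J_L\}$. For $\Lambda\ge4$ and
$\Lambda^{-1/2}\le T\le\Lambda$,
\[
  \big|[F]_p(T)-[F]_{\tilde p}(T)\big|
  \le C\log^2\Lambda\,\big(\Lambda^{-1}+|p-\tilde p|\,\Lambda^{1+a+b}\big).
\]
\end{proposition}

\begin{proof}
Let $\chi_0$ be the piecewise linear function which is $1$ on $[0,1]$ and $0$
on $[2,\infty)$. Put $\chi:=\chi_0(Z/K)$. Note that $\log K\le C\log\Lambda$.

First we estimate the error made by the cutoff. Split according to whether
$\tau_*\ge\Lambda^{-2}$. For $T\le L\le2T$, lemma~\ref{l:I} and \eqref{e:rare2}
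give
\[
  0\le\E\big((1-\chi)F_L\big)
  \le C\log\Lambda\,\big(\mu(Z>K)+\Lambda^{-2}\big)
  \le CT\Lambda^{-1}\log^2\Lambda .
\]
Here we used $(1+T)/K=T/\Lambda$. So $[F]_p(T)$ and $[\chi F]_p(T)$ differ by
at most $C\Lambda^{-1}\log^2\Lambda$.

Let $p(s)$ run from $p$ to $\tilde p$. Consider the space of all regular
segments, modulo $\Gamma$, for all these parameters. On this space the function
\[
  G:=\chi\,F_L\,\psi(L/T)
\]
is locally Lipschitz, and it vanishes on segments without collisions. It has
compact support. Indeed, $Z\le2K$ bounds $n$ from above, and bounds all
$c_k,d_k$ and $\varrho$ from below. Since $L\le2T$, only finitely many
sequences of walls occur modulo $\Gamma$. So any sequence of such segments has
a subsequence converging to a regular segment.

The map $(v_0,L)\mapsto q_{n+1}$ has Jacobian $L^{D-1}J_L$. Hence, in the local
coordinates $(q_0,q_{n+1})$, and with respect to a fixed Lebesgue measure, the
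measure $d\mu\,dL$ has density
\[
  \rho=\frac{\det g_p}{V(p)\,|S^{D-1}|\,L^{D-1}J_L}.
\]
The vector field $\partial/\partial s$ of the coordinates $(s,q_0,q_{n+1})$ is
globally defined, since $\Gamma$ does not depend on $s$. By a partition of
unity, $s\mapsto\int G\,d\mu\,dL$ is Lipschitz, and almost everywhere
\[
  \frac d{ds}\int G\,d\mu\,dL=\int\Big(\dot G+G\frac{\dot\rho}\rho\Big)d\mu\,dL .
\]

On $\{Z\le2K\}$ we have $0\le F_L\le C\log\Lambda$, by lemma~\ref{l:I}. By
lemma~\ref{l:jac} and the Lipschitz continuity of $V$, the integrand is bounded
by $CM_*W\log\Lambda$. It vanishes unless $Z\le2K$ and $T\le L\le2T$. Since
$[\chi F]_p(T)=T^{-2}\int G\,d\mu\,dL$, \eqref{e:rare2} gives
\[
  \Big|\frac d{ds}[\chi F]_{p(s)}(T)\Big|\le CM_*\frac{1+T}T\log^2\Lambda,
  \quad\text{where}\quad
  M_*=\sqrt\Lambda\,(1+T)^{a+b+1/2}.
\]
If $1\le T\le\Lambda$, then $M_*(1+T)/T\le C\Lambda^{1+a+b}$. If
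$\Lambda^{-1/2}\le T\le1$, then $M_*(1+T)/T\le C\Lambda$. Integrate in $s$ to
finish the proof.
\end{proof}

\subsection{Summing the scales}

\begin{proof}[Proof of theorem~\ref{t:main}]
By subdividing the segment from $p$ to $\tilde p$, we may assume that $\eps$ is
so small that $\Lambda:=\eps^{-1/(2+a+b)}\ge4$. Apply lemma~\ref{l:scales} with
$T_0:=\Lambda^{-1/2}$.

To handle the first term, we claim that for $L\le1$,
\[
  \E\big(\log J_L-\min\{1,\log J_L\}\big)\le CL^3 .
\]
Recall that $\log J_L\le CL\sum1/c_k$. If $n=1$ and $\log J_L>1$, then
$c_1\le CL$. If $n\ge2$, then each collision is joined to a different wall by a
flight shorter than $L$, so all $e_k\le CL$. In both cases \eqref{e:rare1}
proves the claim.

So we may replace $\log J$ by $\min\{1,\log J\}$ in the first term, with an
error $CT_0^2=C/\Lambda$. The scales above $\Lambda$ contribute at most
$C\Lambda^{-1}\log\Lambda$. There remain $O(\log\Lambda)$ terms. By
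proposition~\ref{p:scale}, each changes by at most $C\Lambda^{-1}\log^2\Lambda$.
Hence $|h(p)-h(\tilde p)|\le C\Lambda^{-1}\log^3\Lambda$.
\end{proof}

\begin{proof}[Proof of corollary~\ref{t:balls}]
Let $q^1,\dots,q^N\in\R^\nu$ be the centers of the balls. The gas is the
unit-speed billiard for the inner product $\sum m_i|dq^i|^2$. On the torus,
$\Gamma=\Z^{\nu N}$, and the walls are given by
\[
  |q^i-q^j-z|^2-(r_i+r_j)^2,\qquad i<j,\quad z\in\Z^\nu .
\]
Walls of different pairs have independent differentials, since they involve
different sets of balls. If two walls of one pair meet, then $q^i-q^j-z$ and
$q^i-q^j-\tilde z$ are distinct vectors of length $r_i+r_j$. They are parallel
only if they are opposite, and then $|z-\tilde z|=2(r_i+r_j)$, which is
excluded. So (A2) holds. For zero total momentum, use the same functions on
$\R^{\nu N}/\R^\nu$, with the quotient inner product.

In a polytope, take $\Gamma=0$ and only $z=0$, and add one affine function for
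each ball and each face. Two of these affine functions have parallel
differentials only for one ball and two opposite faces. They cannot vanish
together, since the volume is positive. So (A2) holds again.

Admissibility is an open condition, so we can take $\cP$ to be a small closed
ball of parameters. We always have $b=0$, and $a=0$ if the masses are fixed.
\end{proof}

\section{Optimality of the exponent $1/2$}\label{s:sharp}

The example is a square with two small cuts at opposite corners. A curved cut
of size $\delta$ produces entropy on the time scale $1/\delta$. A flat cut
reflects each direction to its mirror image in the diagonal. In the square,
mirror directions have the same free path. Stretching the square by
$O(\delta^2)$ destroys this coincidence, and we shall see that this changes the
entropy by order $\delta$.

\subsection{Expressing the entropy by free paths}

For $p=(\eps,\delta,\sigma)\in[0,1/10]^3$, let $Q_p$ be the set of
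$(x,y)\in\R^2$ such that
\[
  0\le x\le1,\quad 0\le y\le1+\eps,\quad
  (x+1)^2+(y+1)^2\ge2+2\delta,\quad x+y\le2+\eps-\sigma .
\]
With the Euclidean metric, this is a semi-dispersing family with $a=b=0$. It is
obtained from a large torus by removing a disc and several strips, with fixed
axes and varying radii. We call the curved wall the \emph{arc}, and the last
wall the \emph{facet}.

Let $\sigma\le\delta$. Unfold the table in the four sides of the rectangle. We
obtain a plane with two kinds of obstacles. At each point of the lattice
$\cL:=2\Z\times2(1+\eps)\Z$, there is a copy of the convex set
\[
  \cA:=\{(|x|+1)^2+(|y|+1)^2\le2+2\delta\}.
\]
This set lies between the centered discs of radii $\delta/2$ and $\delta$. At
each point of $O+\cL$, where $O:=(1,1+\eps)$, there is a copy of the square
$\{|x|+|y|\le\sigma\}$. Different obstacles are at distance at least $1$.

On the outgoing vectors of a wall, let $d\omega=\cos\phi\,dl\,d\phi$, where $l$
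is arclength and $\phi$ is the angle with the normal. Let $\tau=\tau_\sigma$ be
the return time from the arc to the arc. An obstacle at distance $r$ subtends an
angle at most $C\delta/r$. Summing over obstacles gives
$\omega(\tau\le u)\le C\delta^2u$. Also $\int\tau\,d\omega\le2\pi V$. Hence
$\omega(|\log\delta\tau|>u)\le C\delta e^{-u}$, and so
\begin{equation}\label{e:ui}
  \int_E|\log\delta\tau|\,d\omega\le C\delta\,m\log\frac1m
  \quad\text{if}\quad \omega(E)\le m\delta,\quad m\le\frac12 .
\end{equation}

Flat walls do not change $B$, and $B=0$ on orbits which never meet the arc.
Just after a collision with the arc, $B^+=2\kappa/\cos\phi+B^-$. Here
$\kappa=(2+2\delta)^{-1/2}$, and $0\le B^-\le1/\tau^-$, where $\tau^-$ is the
previous return time. The bounds above give
$\int\tau^{-1}d\omega\le C\delta^2\log(1/\delta)$. Integrating \eqref{e:SC}
between returns, we get
\begin{equation}\label{e:Psi}
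\begin{split}
  \Psi(\eps,\sigma):=2\pi Vh&=\int\log(1+\tau B^+)\,d\omega\\
  &=\int\log\tau_\sigma\,d\omega+\int\log\frac{2\kappa}{\cos\phi}\,d\omega
  +O\Big(\delta^2\log\frac1\delta\Big).
\end{split}
\end{equation}
The last integral depends only on $\delta$. This approximation of the entropy
is familiar from the Lorentz gas with small scatterers \cite{FOK,Ch91,BZ}.

\subsection{The effect of the facet}

Take the ray from $O$ which makes the angle $\phi$ with $(-1,-1)$. Ignore the
squares, and let $\ell(\phi)$ be the distance from $O$ to the center of the
first copy of $\cA$ which the ray meets. The copies of $\cA$ are symmetric about
$O$, so opposite rays have the same $\ell$. In appendix~\ref{a:tail} we show
that, for $R\ge1$,
\begin{equation}\label{e:tail}
  \big|\{\phi:\ell(\phi)>R/\delta\}\big|\le C/R .
\end{equation}
Define
\[
  \gamma_\eps(\phi):=\log\frac{\ell(\phi)+\ell(-\phi)}
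  {2\sqrt{\ell(\phi)\ell(-\phi)}}\ \ge0 .
\]

\begin{lemma}\label{l:facet}
Let $\sigma=t\delta$, with $t>0$ small. There is a set
$\cG\subset(-\pi/2,\pi/2)$, whose complement has measure at most $C\sqrt t$,
such that
\[
  \Psi(\eps,\sigma)-\Psi(\eps,0)
  =\sqrt2\,\sigma\int_{\cG}\gamma_\eps(\phi)\cos\phi\,d\phi
  +O\Big(\sigma\sqrt t\log\frac1t+\delta^2\log\frac1\delta\Big).
\]
The constants do not depend on $\eps$, $\delta$ or $t$.
\end{lemma}

\begin{proof}
Put $R:=t^{-1/2}$. Call a direction good if $\ell\le R/\delta$, and the line
through $O$ in this direction satisfies the following for every obstacle whose
center $z$ has $0<|z-O|\le2R/\delta$.
\begin{itemize}
\item If the obstacle is a square, the line is farther than $2\sigma$ from $z$.
\item If it is a copy of $\cA$, the line is farther than $\sigma$ from both
  supporting lines of the obstacle which are parallel to it.
\end{itemize}
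The support function of $\cA$ is $\delta$-Lipschitz in the angle. So each
obstacle excludes directions of measure at most $C\sigma/|z-O|$. By
\eqref{e:tail}, the directions which are not good have measure at most
$C/R+C\sigma R/\delta\le C\sqrt t$. Let $\cG$ be the set of
$\phi\in(-\pi/2,\pi/2)$ such that $\phi$ and $-\phi$ are both good.

Consider a collision with the facet, with outgoing angle $\phi\in\cG$. It takes
place within $\sigma$ of $O$. By goodness, its forward and backward rays meet
the same copies of $\cA$ first as the parallel rays from $O$, and they meet no
square before that. So the orbit left the arc $\ell(-\phi)+O(\delta)$ time
units earlier, and returns to the arc $\ell(\phi)+O(\delta)$ time units later.
If the facet is removed, the unfolded orbit goes straight on instead, and
reaches the arc after $\ell(-\phi)+O(\delta)$ time units. Since $\ell\ge1$, for
this orbit
\[
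  \log\frac{\tau_\sigma}{\tau_0}
  =\log\frac{\ell(\phi)+\ell(-\phi)}{2\ell(-\phi)}+O(\delta).
\]

Let $E$ be the set of outgoing vectors on the arc which hit the facet before
they return. Outside $E$ we have $\tau_\sigma=\tau_0$. The first hit maps $E$
injectively to collisions with the facet, and preserves $\omega$. We have just
seen that its image contains all collisions with $\phi\in\cG$. The facet has
length $\sqrt2\sigma$, and $\cG$ is symmetric. So this part of $E$ gives the
main term, with an error $O(\sigma\delta)$. The rest of $E$ has measure at most
$C\sigma\sqrt t=Ct^{3/2}\delta$. Apply \eqref{e:ui} to it in both tables, and
use \eqref{e:Psi}.
\end{proof}

\subsection{Breaking the symmetry}

For $\eps=0$ the copies of $\cA$ are symmetric in the diagonal, so
$\gamma_0\equiv0$.

\begin{lemma}\label{l:break}
There is $c>0$ such that, for every small $\delta$, there is
$0<\eps\le C\delta^2$ with
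\[
  \big|\{\phi\in(-\pi/4,\pi/4):\ \ell(-\phi)\ge2\ell(\phi)\}\big|\ge c .
\]
\end{lemma}

\begin{proof}
Let $X:=\lfloor1/(300\delta)\rfloor$, and define $\lambda=1+\eps$ by
$\lambda^2=1+1/(24X^2)$. Then $\eps\le C\delta^2$. Move the origin to $O$ and
reverse both axes. The copies of $\cA$ are now centered at $(m,\lambda n)$, with
$m$ and $n$ odd. If the ray $\phi$ has slope $u$, then the ray $-\phi$ has slope
$1/u$.

Take odd coprime $m,n\in[X,2X]$, and a slope $u$ with
\[
  |u-\lambda n/m|\le\delta/(4X).
\]
These intervals of slopes are disjoint, since different fractions $n/m$ differ
by at least $1/(4X^2)$. The number of pairs $(m,n)$ is of order $X^2$. So the
total length of the intervals is of order $\delta X$, which is bounded below.
The ray of slope $u$ passes within $\delta/2$ of $(m,\lambda n)$. Hence
$\ell(\phi)\le3X$.

Suppose that $\ell(-\phi)\le6X$. Then the ray of slope $1/u$ passes within
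$\delta$ of a point $(m',\lambda n')$, with integers $0<m',n'\le6X$. So
$|m'-\lambda n'u|\le\delta\sqrt{1+u^2}\le3\delta$. It follows that
$|m'-\lambda^2nn'/m|\le5\delta$. Multiply by $m$ to get
\[
  \Big|mm'-nn'-\frac{nn'}{24X^2}\Big|\le10\delta X\le\frac1{30}.
\]
Since $0<nn'/(24X^2)\le1/2$, the integer $mm'-nn'$ must be zero. Then $m$
divides $n'$, because $m$ and $n$ are coprime. So $nn'\ge X^2$, and the left
side is at least $1/24$. This is a contradiction. Hence
$\ell(-\phi)>6X\ge2\ell(\phi)$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{t:sharp}]
Take $\eps$ from lemma~\ref{l:break}. On the set in that lemma,
$\gamma_\eps\ge\log(3/\sqrt8)>0$ and $\cos\phi\ge1/2$. Apply
lemma~\ref{l:facet} to $\eps$ and to $0$. Fix $t$ small enough, independently
of $\delta$. Then there is $c_1>0$ such that, for all small $\delta$,
\[
  \Psi(\eps,t\delta)-\Psi(\eps,0)-\Psi(0,t\delta)+\Psi(0,0)\ge2c_1\delta .
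\]
Hence $|\Psi(\eps,\sigma)-\Psi(0,\sigma)|\ge c_1\delta$ for $\sigma=0$ or for
$\sigma=t\delta$. The areas of these two tables differ by $\eps=O(\delta^2)$,
and $h$ is bounded. So, with $c_2,c>0$ independent of $\delta$,
\[
  |h(\eps,\delta,\sigma)-h(0,\delta,\sigma)|\ge c_2\delta\ge c\sqrt\eps .
\]
Finally, let $\delta\to0$.
\end{proof}

\section{Conclusions}

The entropy is H\"older continuous in every semi-dispersing family, with an
exponent which does not depend on the dimension. In particular, this holds for
hard ball gases with any number of balls. For changes of radii in cylindric
billiards, the critical exponent is $1/2$. So a proof that the entropy of the
hard ball gas is Lipschitz or differentiable would have to use more than the
cylindric form of its walls.

\appendix

\section{Measure of nearly singular segments}\label{a:rare}

We prove lemma~\ref{l:rare}. By (A2) and compactness, there is $t_0>0$ with the
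following property on all tables. If $f_j\le t_0$, then $|f_j'|\ge t_0$. If
$f_i,f_j\le t_0$ and $i\ne j$, then $|f_i'\wedge f_j'|\ge t_0$. Use $f_j$, or
$(f_i,f_j)$, as part of a local coordinate system. We find that $\partial Q_p$
has area at most $C$, and that
\begin{equation}\label{e:geom}
\begin{gathered}
  \operatorname{vol}\{q\in Q_p: f_j\le t\text{ for some }j\}\le Ct,\\
  \operatorname{area}\{q\in Q_p: f_j=0\text{ and }f_i\le t
  \text{ for some }i\ne j\}\le Ct .
\end{gathered}
\end{equation}
At a point of $Q_p\setminus Q_{\tilde p}$, some $f_j(p,\cdot)$ is at most
$C|p-\tilde p|$. So $V$ is Lipschitz, and by (A1) it is bounded below.

In \eqref{e:santalo}, a factor $1/c_k$ cancels the factor $\ip{v,n(q)}$. The
first bound in \eqref{e:rare1} now follows from \eqref{e:geom}. The second
follows because $\{v:0<\ip{v,n(q)}\le t\}$ has measure at most $Ct$. The times
within $t$ of $0$, $L/2$ or $L$ have measure at most $4t$. So we also have
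\begin{equation}\label{e:dk}
  \E\sum_kc_k^{-1}\one_{d_k\le t}\le C(1+L)t .
\end{equation}

Next we claim that
\begin{equation}\label{e:miss}
  \mu(\varrho\le t)\le C(1+L)t .
\end{equation}
We may assume that $t$ is small. First discard the segments for which some
$f_i$ is at most $Ct$ at an endpoint, or some $e_k\le Ct$. By \eqref{e:geom}
and \eqref{e:rare1}, they have measure at most $C(1+L)t$.

On a remaining segment with $\varrho\le t$, some $f_i$ has a critical point
inside a flight, with value at most $t$. On the part of this flight within
$\sqrt t$ of the critical point, Taylor's formula gives
\begin{equation}\label{e:tube}
  f_i(q)\le Ct,\qquad|f_i'(v)|\le C\sqrt t .
\end{equation}
The flight does not end within this distance, because such segments were
discarded. So the orbit spends time at least $\sqrt t$ in the set of phase
points satisfying \eqref{e:tube} for some $i$. This set has measure at most
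$Ct^{3/2}$. By the invariance of $\mu$ and Markov's inequality, these orbits
have measure at most $CLt$. This proves \eqref{e:miss}.

Let $\Omega$ be the event that $\varrho$ and all $c_k,d_k$ are at least
$1/(2K)$. It contains $\{Z\le2K\}$. Sum \eqref{e:rare1}, \eqref{e:dk} and
\eqref{e:miss} over dyadic values of $t$ to get
\[
  \E(W\one_\Omega)\le C(1+L)\log K .
\]
The same three estimates give $\mu(\Omega^c)\le C(1+L)/K$. Since $Z\le W$,
Markov's inequality on $\Omega$ completes the proof of \eqref{e:rare2}.

\section{Long free paths in a lattice}\label{a:tail}

We prove \eqref{e:tail}. It is a version, with a fixed starting point, of the
tail bound for free paths in \cite{BGW}.

Suppose that $\ell(\phi)>R/\delta$. Take the rectangle of length $R/(2\delta)$
and width $\delta$ which starts at $O$ and has the ray as its axis. It contains
no point of $\cL$, since $\cA$ contains a disc of radius $\delta/2$. Apply the
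area-preserving linear map which is diagonal in the frame of the ray, and takes
the rectangle to a square of side $\sqrt{R/2}$.

The image of $\cL$ has bounded covolume. If its shortest vector has length $r$,
then both vectors of a reduced basis have length at most $C/r$. So its covering
radius is at most $C/r$. Since the lattice misses the square,
$r\le C/\sqrt R$.

Undo the linear map. We get a nonzero $z\in\cL$ whose component along the ray
is at most $C/\delta$, and whose transversal component is at most $C\delta/R$.
For each $z$, this confines $\phi$ to a set of measure at most
$C\delta/(R|z|)$. Summing over $0<|z|\le C/\delta$ gives $C/R$.

\end{document}
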